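\documentclass[11pt]{amsart}
\usepackage{amssymb}

\title[Simplicity in Finite Regularity]{The Simplicity of Groups of Diffeomorphisms and Contact Diffeomorphisms of Finite Regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{subsection}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand\R{\mathbb{R}}
\newcommand\id{\mathrm{id}}
\newcommand\cD{\mathcal{D}}
\newcommand\cG{\mathcal{G}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cR{\mathcal{R}}
\newcommand\cW{\mathcal{W}}
\newcommand\one{\mathbf{1}}
\newcommand\eps{\varepsilon}
\newcommand\norm[1]{\|#1\|}

\begin{document}

\begin{abstract}
For a connected manifold $M$, it is shown that the identity component of the group of compactly supported $C^r$ diffeomorphisms is simple when $r=\dim M+1$. This is the case left open by Mather's theorem. The same argument proves simplicity, for every $r\ge 2$, of the identity component of the group of compactly supported contact diffeomorphisms that are of class $C^r$ together with their conformal factors. In the proof, a spectral gap for the action of a simple Lie group takes the place of Mather's rescaling.
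\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Much of global analysis is carried out in groups of diffeomorphisms with only finitely many derivatives. Their topological and differentiable structure was worked out by Ebin \cite{E} and Omori \cite{O}. For contact diffeomorphisms of Folland-Stein class it was worked out by Bland and Duchamp \cite{BD}, whose main difficulty was to parameterize the group without losing derivatives. Once such a group is in hand, the first algebraic question is whether its identity component is simple. By an argument of Epstein \cite{Ep1}, this comes down to writing each element as a product of commutators, and here too no derivative may be lost.

For the full diffeomorphism group of a $d$-dimensional manifold, Thurston \cite{Th} proved simplicity in class $C^\infty$. Mather \cite{M2,M3} proved it in class $C^r$ for every $r\ge1$ other than $d+1$. His method rests on a rescaling by a factor $A$, which multiplies the $C^r$ norm by $A^{d+1-r}$ and so gains nothing when $r=d+1$. That case has remained open, even for $C^2$ diffeomorphisms of the circle; see \cite{M4}, and see \cite{CKK} for nearby classes in dimension one. Mather \cite{M5} also showed that the closely related group of compactly supported $C^1$ diffeomorphisms of the line with derivative of bounded variation is \emph{not} perfect.

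Less is known for contact manifolds of dimension $2n+1$. Tsuboi \cite{Ts} proved simplicity in class $C^r$ for $1\le r<n+\frac32$, and Rybicki \cite{Ry} proved it in class $C^\infty$. We know of no result for finite $r$ above Tsuboi's range. Horizontal and transverse derivatives scale differently under contact dilations, so that rescaling now fails for a whole interval of values of $r$.

In this paper, we settle Mather's remaining case: \emph{the identity component of the group of compactly supported $C^{d+1}$ diffeomorphisms of a connected $d$-manifold is simple, for every $d\ge1$} (Theorem~\ref{thm:ordinary}). The proof does not distinguish one value of $r\ge2$ from another, and it applies to contact manifolds as well. There it shows that \emph{the compactly supported contact diffeomorphisms which are of class $C^r$ together with their conformal factors form a group with simple identity component, for every $r\ge2$} (Theorem~\ref{thm:contact}). These are the contact diffeomorphisms whose lifts to the symplectization are of class $C^r$.

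The idea is to cut a small diffeomorphism into a bounded number of factors, to conjugate them, and to multiply them together again so that the $C^r$ norm is halved. Conjugation by random translations makes the derivatives of order $r$ small in the mean. They may still be large on a set of small measure, which can have structure at arbitrarily many scales. The part of the diffeomorphism that lives on this set is then spread out by an expanding family of projective maps. The existence of such families is a theorem of Bourgain and Yehudayoff \cite{BY} in dimension one, and of Boutonnet, Ioana and Salehi Golsefidy \cite{BIS} in general. This theorem and the $C^\infty$ theorems of Thurston and Rybicki are the only deep results that we quote.

Several other devices are borrowed. We use the generating functions of \cite{Ly}, the paraproduct of \cite{Bo}, and the truncation of \cite{Liu,AF}. The passage from halving the norm to perfectness is a form of the infinite repetition in \cite{An,M1}. Proposition~\ref{prop:packing}, which handles all scales at once, was suggested by the routing of disjoint paths in expander graphs \cite{FFP}.

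Section~\ref{sec:local} collects the operations on small diffeomorphisms that we need. It contains nearly everything that is special to the contact case. In Section~\ref{sec:reduction}, we show how to halve the norm. In Section~\ref{sec:simple}, we deduce that the groups are perfect, and then that they are simple.

\subsection{Notation}
\label{notation}

We fix an integer $r\ge2$ and a connected smooth manifold $M$ without boundary, of dimension $d\ge1$. Two cases are treated in parallel.

In the \emph{ordinary case}, $\cD^r(M)$ is the group of $C^r$ diffeomorphisms that can be joined to the identity by a path which is continuous in the $C^r$ topology and supported in a compact set.

In the \emph{contact case}, $d=2n+1\ge3$ and $M$ carries a smooth contact form $\eta$. The word \emph{diffeomorphism}, when used for a group element, then means a $C^r$ diffeomorphism $f$ such that
\[
 f^*\eta=e^{\lambda_f}\eta\quad\text{with $\lambda_f$ of class $C^r$,}
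\]
and we use the topology of $C^r$ convergence of $f$ and $\lambda_f$. The group $\cD^r_{cont}(M)$ is defined by paths as before. It depends only on the contact structure. In this case the vector fields that we integrate are contact vector fields, and to \emph{cut off} such a field means to multiply its Hamiltonian by a cutoff function. On $\R^{2n+1}$ we use coordinates $(x,y,z)$ and the form $\eta_0=dz-y\cdot dx$. The field with Hamiltonian $H$ is
\[
 X_H=-H_y\cdot\partial_x+(H_x+yH_z)\cdot\partial_y+(H-y\cdot H_y)\,\partial_z,
 \qquad \mathcal L_{X_H}\eta_0=H_z\,\eta_0 .
\]

We write $G$ for $\cD^r(\R^d)$ or $\cD^r_{cont}(\R^d)$, according to the case. The dilation $D_t$ is multiplication by $t$ in the ordinary case, and $D_t(x,y,z)=(tx,ty,t^2z)$ in the contact case. The \emph{displacement} of a diffeomorphism $f$ of $\R^d$ is
\[
 u_f=f-\id\quad\text{(ordinary case)},\qquad u_f=(f-\id,\lambda_f)\quad\text{(contact case)}.
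\]
Products of diffeomorphisms are compositions. In both cases $u_{fg}=u_f\circ g+u_g$, and therefore
\begin{align}
 u_{fg^{-1}}&=(u_f-u_g)\circ g^{-1},\label{eq:quot}\\
 u_{gfg^{-1}}&=(u_g\circ f-u_g+u_f)\circ g^{-1}.\label{eq:conj}
\end{align}

Distances in $\R^d$ are measured in the maximum norm. A \emph{cube} $Q$ is closed and has sides parallel to the axes. Its side is $\ell(Q)$, its volume is $|Q|$, and $tQ$ is the concentric cube of side $t\ell(Q)$. We set $I_a=[-a,a]^d$. For a function $\varphi$, let $|\varphi|_j=\max_{|\beta|\le j}|\partial^\beta\varphi|$ pointwise, let $\norm{\varphi}_j=\sup|\varphi|_j$, and let $\norm{\varphi}_{j,2}$ be the norm in the Sobolev space $W^{j,2}$. The \emph{norm} of a diffeomorphism is
\[
 \norm f=\norm{u_f}_r .
\]
As in \cite{BD}, we write $X\prec Y$ for $X\le CY$. Here $C$ may depend only on $d$ and $r$. A quantity is \emph{small} if it is less than a suitable positive constant depending only on $d$ and $r$, and a diffeomorphism is small if its norm is.

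\section{Local analysis of small diffeomorphisms}
\label{sec:local}

In this section, all diffeomorphisms are supported in $I_6$. We begin with estimates for composition and with a parameterization by functions. We then show how to divide a diffeomorphism into fractions of prescribed size, and how to multiply diffeomorphisms so that their displacements add without being shifted.

\subsection{Estimates for composition}

\begin{lemma}
\label{lem:comp}
\textup{(i)} If $f$ is small, then $f$ and $f^{-1}$ are $2$-Lipschitz, $\norm{f^{-1}}\prec\norm f$, and $|\varphi\circ f|_r\prec|\varphi|_r\circ f$ for every $C^r$ function $\varphi$.

\textup{(ii)} If $\sum_{i=1}^k\norm{f_i}$ is small, then $\norm{f_k\cdots f_1}\prec\sum_i\norm{f_i}$. The constant does not depend on $k$.

\textup{(iii)} If $f$ is small and supported in a cube $Q$, and $\varphi$ is of class $C^{r+1}$ on $Q$, then $|\varphi\circ f-\varphi|_r\prec\norm f\,\sup_Q|\varphi|_{r+1}$ on $Q$.
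\end{lemma}

\begin{proof}
Part (i) follows from the chain rule and the inverse function theorem. For (ii), write $u_{f_k\cdots f_1}=\sum_i u_{f_i}\circ(f_{i-1}\cdots f_1)$ and use (i), noting by induction that the partial products remain small. For (iii), let $w=f-\id$. The maps $\id+sw$, $0\le s\le1$, preserve $Q$, and
\[
 \varphi\circ f-\varphi=\int_0^1\big((d\varphi)\circ(\id+sw)\big)\cdot w\,ds .\qedhere
\]
\end{proof}

\begin{definition}
A family of diffeomorphisms is \emph{tame} if its members are the time-one maps of a $C^\infty$-bounded family of smooth vector fields supported in $I_6$.
\end{definition}

By \eqref{eq:conj} and Lemma~\ref{lem:comp}(iii), we have $\norm{gfg^{-1}}\le C\norm f$ for $f$ small and $g$ in a tame family, with $C$ depending on the family. If $\norm{u_g}_{r+1}$ is small, then $\norm{gfg^{-1}}\prec\norm f$. We also note that a diffeomorphism supported in a finite disjoint union of cubes preserves each cube, and is the product of its restrictions to them.

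\subsection{Potentials}

Set $m=r$ in the ordinary case and $m=r+1$ in the contact case. A \emph{potential} is a $C^m$ function $p$ supported in $I_6$, with $\norm p_m$ small. It takes values in $\R^d$ in the ordinary case and in $\R$ in the contact case.

\begin{lemma}
\label{lem:potential}
To each potential $p$ there correspond an element $F(p)$ of $G$ and an auxiliary $C^r$ diffeomorphism $A_p$ of $\R^d$, not necessarily contact, with the following properties.

\textup{(i)} Every small diffeomorphism has the form $F(p)$. Moreover, $\norm{F(p)}\prec\norm p_m\prec\norm{F(p)}$ and $\norm{A_p-\id}_r\prec\norm p_m$.

\textup{(ii)} The values $A_p(\zeta)-\zeta$ and $u_{F(p)}(A_p(\zeta))$ are fixed smooth functions of $\zeta$ and of the $(m-r)$-jet of $p$ at $\zeta$. They vanish when the jet does.

\textup{(iii)} $F(p)$ is supported in a given cube if and only if $p$ is, and it is smooth if and only if $p$ is.

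\textup{(iv)} $\norm p_{m,2}\prec\norm{u_{F(p)}}_{r,2}$.
\end{lemma}

\begin{proof}
In the ordinary case, take $F(p)=\id+p$ and $A_p=\id$.

In the contact case, let $f(x,y,z)=(x',y',z')$ be small. We use $\zeta=(x,y',z)$ as coordinates, let $A_p$ be the map $\zeta\mapsto(x,y,z)$, and set $p(\zeta)=z'-z-y'\cdot(x'-x)$. The equation $f^*\eta_0=e^{\lambda_f}\eta_0$ is equivalent to
\begin{equation}
\label{eq:dp}
 dp=(y'-e^{\lambda_f}y)\cdot dx-(x'-x)\cdot dy'+(e^{\lambda_f}-1)\,dz .
\end{equation}
Hence $p$ is of class $C^{r+1}$, and
\begin{equation}
\label{eq:gen}
 y=\frac{y'-p_x}{1+p_z},\quad x'=x-p_{y'},\quad z'=z+p-y'\cdot p_{y'},\quad e^{\lambda_f}=1+p_z .
\end{equation}
Conversely, for any potential $p$ these formulas define $A_p$ and a diffeomorphism $f=F(p)$. The path $F(sp)$, $0\le s\le1$, shows that $F(p)\in G$. By \eqref{eq:dp}, the $1$-jet of $p$ at $\zeta$ is a smooth function of $\zeta$ and $u_f(A_p(\zeta))$ that vanishes when $u_f(A_p(\zeta))=0$. Thus $|p|_m\prec|u_f|_r\circ A_p$. All four assertions follow from this and \eqref{eq:gen}.
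\end{proof}

\begin{lemma}
\label{lem:smoothing}
Let $0<\delta<1$. Every small $f$ supported in $I_1$ is a product $f=f'S$ of diffeomorphisms supported in $I_2$, where
\[
 \norm{f'}+\norm S\prec\norm f,\qquad\norm{u_{f'}}_0\prec\delta\norm f,
\]
and $S=F(q)$ with $\norm q_j\le C_{j,\delta}\norm f$ for all $j$.
\end{lemma}

\begin{proof}
Write $f=F(p)$, and let $q$ be the mollification of $p$ at scale $\delta$. Then $\norm q_m\le\norm p_m$ and $\norm{p-q}_{m-r}\prec\delta\norm f$. By Lemma~\ref{lem:potential}(ii), both $|A_p-A_q|$ and $|u_f\circ A_p-u_S\circ A_q|$ are $\prec\delta\norm f$. Since $\norm{u_S}_1\prec1$, it follows that $\norm{u_f-u_S}_0\prec\delta\norm f$. Now apply \eqref{eq:quot} to $f'=fS^{-1}$.
\end{proof}

\subsection{Division into fractions}

\begin{proposition}
\label{prop:fractions}
Let $f$ be small and supported in a cube $Q$, and let $a_1,\dots,a_K\ge0$ have sum $1$. Then $f=f_K\cdots f_1$, where $f_i$ is supported in $Q$ and $\norm{f_i}\prec a_i\norm f$.
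\end{proposition}

In the ordinary case this is immediate. In the contact case the path $F(sp)$ cannot be used, because its velocity loses a derivative, and we need two lemmas.

\begin{lemma}
\label{lem:para}
Let $a$ and $w$ be $C^r$ functions supported in a cube $Q\subset I_6$. Then $a\,dw=dP+\beta$, where the function $P$ and the one-form $\beta$ are of class $C^r$, are supported in $Q$, and satisfy $\norm P_r+\norm\beta_r\prec\norm a_r\norm w_r$.
\end{lemma}

\begin{proof}
We may assume that $\norm a_r=\norm w_r=1$. Choose a smooth kernel supported in $I_1$, with integral $1$ and with vanishing moments of orders $1,\dots,r$. Let $\rho_k$ be its rescaling to $I_{2^{-k}}$. Set $w_0=\rho_0*w$ and $w_k=(\rho_k-\rho_{k-1})*w$ for $k\ge1$. Then $\sum w_k$ converges to $w$ in $C^r$, and
\[
 \norm{w_k}_j\prec2^{k(j-r)}\qquad(0\le j\le r+1).
\]
Let $\theta_k$ vanish within distance $2^{1-k}$ of the complement of $Q$, equal $1$ at distance greater than $2^{2-k}$ from it, and satisfy $\norm{\theta_k}_j\prec2^{kj}$ for $j\le r$. The function $a_k=\rho_k*(\theta_ka)$ is supported in $Q$. Because $a$ vanishes to order $r$ on $\partial Q$,
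\[
 \norm{a-a_k}_j\prec2^{k(j-r)}\quad(0\le j\le r),\qquad\norm{a_k}_{r+1}\prec2^k .
\]
Put
\[
 P=\sum_k a_kw_k,\qquad\beta=\sum_k(a-a_k)\,dw_k-\sum_kw_k\,da_k .
\]
For $|\gamma|\le r$, the Leibniz rule and the assumption $r\ge2$ give
\begin{gather*}
 \partial^\gamma(a_kw_k)=a\,\partial^\gamma w_k+O(2^{-k}),\qquad
 \partial^\gamma(w_k\,da_k)=(\partial^\gamma w_k)\,da+O(2^{-k}),\\
 \partial^\gamma\big((a-a_k)\,dw_k\big)=O(2^{-k}).
\end{gather*}
So the three series converge in $C^r$, with sums of norm $\prec1$. Their definitions give $dP+\beta=a\,dw$.
\end{proof}

\begin{lemma}
\label{lem:hamiltonian}
In the contact case, let $g$ be small and supported in a cube $Q$. There is a $C^{r+1}$ function $H$ supported in $Q$ such that $v_H=(X_H,H_z)$ satisfies $\norm{v_H-u_g}_r\prec\norm g^2$.
\end{lemma}

\begin{proof}
Let $w^x,w^y,w^z$ be the components of $g-\id$. The equation $g^*\eta_0=e^{\lambda_g}\eta_0$ reads
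\[
 d(w^z-y\cdot w^x)=(e^{\lambda_g}-1)\eta_0+w^y\cdot dx-w^x\cdot dy+w^y\cdot dw^x .
\]
Write $w^y\cdot dw^x=dP+\beta$ by Lemma~\ref{lem:para}, and set $H=w^z-y\cdot w^x-P$. Then
\[
 dH=(e^{\lambda_g}-1)\eta_0+w^y\cdot dx-w^x\cdot dy+\beta ,
\]
so $H$ is of class $C^{r+1}$. The components of $X=X_H$ satisfy $dH=H_z\eta_0+X^y\cdot dx-X^x\cdot dy$. Comparing coefficients shows that $X^x-w^x$, $X^y-w^y$ and $H_z-\lambda_g$ have $C^r$ norm $\prec\norm g^2$. The same is then true of $X^z-w^z=y\cdot(X^x-w^x)-P$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fractions}]
Let $s_i=a_1+\dots+a_i$ and $\varrho(h,h')=\norm{u_h-u_{h'}}_r$. It suffices to find diffeomorphisms $\id=h_0,h_1,\dots,h_K=f$, supported in $Q$, with
\begin{equation}
\label{eq:chain}
 \varrho(f,h_i)=(1-s_i)\norm f,\qquad\varrho(h_i,h_{i-1})\le4a_i\norm f .
\end{equation}
Indeed, by \eqref{eq:quot} we may then take $f_i=h_ih_{i-1}^{-1}$. In the ordinary case, let $h_i=\id+s_iu_f$.

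In the contact case, consider any $h$ supported in $Q$ with $0<\varrho(f,h)\le\norm f$. Apply Lemma~\ref{lem:hamiltonian} to $g=fh^{-1}$. Since $u_g\circ h=u_f-u_h$ and $\norm g\prec\varrho(f,h)$ is small,
\[
 \norm{v_H\circ h-(u_f-u_h)}_r\le\tfrac14\varrho(f,h).
\]
The flow $\phi^s$ of $X_H$ satisfies $u_{\phi^s}=\int_0^sv_H\circ\phi^t\,dt$. The derivatives of $v_H$ of order at most $r$ are uniformly continuous, so $h'=\phi^sh$ has displacement $u_h+s\,v_H\circ h+o(s)$ in $C^r$. For all sufficiently small $s>0$ we obtain $\varrho(f,h')\le(1-s/2)\varrho(f,h)$ and $\varrho(h',h)\le2s\,\varrho(f,h)$. Thus there are $h'\ne h$, supported in $Q$ and arbitrarily close to $h$, with
\begin{equation}
\label{eq:step}
 \varrho(h',h)\le4\big(\varrho(f,h)-\varrho(f,h')\big).
\end{equation}

Suppose that $h_{i-1}$ has been found. The diffeomorphisms $h$ supported in $Q$ with $(1-s_i)\norm f\le\varrho(f,h)\le\norm f$ form a complete metric space containing $h_{i-1}$. By Ekeland's principle \cite{Ek}, this space has a point $h_i$ such that \eqref{eq:step} holds for $(h,h')=(h_{i-1},h_i)$, while it fails for $h=h_i$ and every other point $h'$ of the space. The previous paragraph forces $\varrho(f,h_i)=(1-s_i)\norm f$, and \eqref{eq:chain} follows.
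\end{proof}

\subsection{Superposition}

In a product $eh$, the displacement of $e$ is evaluated at $h(\xi)$ rather than at $\xi$. If $e$ is supported in very small cubes, the shift may be much larger than the cubes. The next lemma removes the shift by a conjugation.

\begin{lemma}
\label{lem:super}
Let $h$ be small and supported in $I_5$. Let $e=\prod_Qe_Q$ be a finite product of small diffeomorphisms, where $e_Q$ is supported in the cube $Q$, and the cubes $8Q$ are disjoint and lie in $I_5$. Then there is a diffeomorphism $c$ supported in $I_5$, with $\norm c\prec\norm h$, such that $h'=cec^{-1}h$ satisfies
\[
 |u_{h'}-u_h|_r\prec\sum_Q\norm{e_Q}\,\one_{8Q}.
\]
\end{lemma}

\begin{proof}
Write $h=F(p)$. Let $\zeta_Q$ be the point that $A_p$ maps to the center of $Q$, and let $Q'$ be the cube of side $2\ell(Q)$ centered at $\zeta_Q$. Since $A_p(2Q')\subset8Q$, the cubes $2Q'$ are disjoint and lie in $I_5$. Choose $\chi_Q$ supported in $2Q'$ and equal to $1$ on $Q'$, with $\norm{\chi_Q}_j\prec\ell(Q)^{-j}$ for $j\le m$. Let $P_Q$ be the Taylor polynomial of $p$ at $\zeta_Q$ of degree $m-1$, and set
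\[
 q=p-\sum_Q\chi_Q\,(p-P_Q),\qquad c=F(q).
\]
Taylor's theorem gives $\norm q_m\prec\norm p_m$. By Lemma~\ref{lem:potential}(ii), $c=h$ outside $\bigcup8Q$, so $c^{-1}h$ is supported in this union and preserves each cube $8Q$.

Also $A_q(\zeta_Q)=A_p(\zeta_Q)$, and therefore $Q\subset A_q(Q')$. On $Q'$, the function $q$ is a polynomial of degree less than $m$ with small coefficients. Hence $u_c$ is smooth on $Q$, with $|u_c|_{r+1}\prec1$ there. By Lemma~\ref{lem:comp}(iii), the function $\varphi=u_c\circ e-u_c+u_e$ satisfies $|\varphi|_r\prec\sum\norm{e_Q}\one_Q$. Finally, \eqref{eq:conj} gives $u_{h'}-u_h=\varphi\circ(c^{-1}h)$.
\end{proof}

\section{Reduction of the norm}
\label{sec:reduction}

In this section, we carry out the three steps described in the introduction: averaging, truncation and spreading. They are assembled in Proposition~\ref{prop:reduction}.

\subsection{Averaging}

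For $v\in\R^d$, let $T_v$ be translation by $v$ in the ordinary case. In the contact case, write $v=(a,b,c)$ and let
\[
 T_v(x,y,z)=(x+a,\ y+b,\ z+c+b\cdot x).
\]
This map preserves $\eta_0$. In both cases, $T_v$ is the time-one map of an affine vector field. Fix a compact neighbourhood $V$ of $0$ such that, for $v\in V$, the trajectories starting in $I_2$ stay in $I_3$ up to time one. Cutting off these fields outside $I_5$ gives a tame family that agrees with the maps $T_v$ on $I_2$. We use the same notation for it.

\begin{lemma}
\label{lem:average}
Given $\gamma>0$, there are an integer $L$ and a number $\delta>0$ with the following property. Every small $f$ supported in $I_1$ can be written as
\[
 f=f_L'S_L\cdots f_1'S_1,
\]
where $f_i'$ and $S_i$ are obtained by Lemma~\ref{lem:smoothing} from a diffeomorphism of norm $\prec\norm f/L$. Moreover, there are $v_1,\dots,v_L\in V$ such that
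\[
 h=(T_{v_L}f_L'T_{v_L}^{-1})\cdots(T_{v_1}f_1'T_{v_1}^{-1})
\]
is supported in $I_3$ and satisfies $\norm h\prec\norm f$ and $\norm{u_h}_{r,2}\le\gamma\norm f$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:fractions} with all $a_i=1/L$, and then apply Lemma~\ref{lem:smoothing} to each factor. This gives $\norm{f_i'}\prec\norm f/L$ and $\norm{u_{f_i'}}_0\prec\delta\norm f/L$.

Choose the $v_i$ independently at random, according to a fixed smooth probability density supported in $V$. Let $h_i$ be the product of the first $i$ conjugates, counted from the right, and put
\[
 Y_i=u_{h_i}-u_{h_{i-1}}=u_{T_{v_i}f_i'T_{v_i}^{-1}}\circ h_{i-1}.
\]
By Lemma~\ref{lem:comp}, $\norm{h_i}\prec\norm f$ and $\norm{Y_i}_r\prec\norm f/L$.

As $T_v$ is affine, $u_{T_vf_i'T_v^{-1}}(\xi)=B_v\,u_{f_i'}(T_v^{-1}\xi)$ for a matrix $B_v$ depending smoothly on $v$. The map $v\mapsto T_v^{-1}\xi$ is a diffeomorphism of $\R^d$ depending smoothly on $\xi$. So the average over $v$ is the image of $u_{f_i'}$ under a fixed integral operator with smooth kernel, and its $C^r$ norm is $\prec\norm{u_{f_i'}}_0$. The conditional expectation $\bar Y_i$ of $Y_i$, given $v_1,\dots,v_{i-1}$, therefore satisfies $\norm{\bar Y_i}_r\prec\delta\norm f/L$.

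The differences $Y_i-\bar Y_i$ are supported in $I_3$, and they are orthogonal as random vectors in $W^{r,2}$. It follows that the expectation of $\norm{u_{h_L}}_{r,2}^2$ is $\prec(L^{-1}+\delta^2)\norm f^2$. Take $L$ large and $\delta$ small.
\end{proof}

\subsection{Truncation}

\begin{definition}
A diffeomorphism is \emph{$\sigma$-sparse} if it is supported in a finite union of cubes $Q$ such that the cubes $32Q$ are disjoint, lie in $I_4$, and have total volume at most $\sigma$.
\end{definition}

\begin{lemma}
\label{lem:truncate}
There is an integer $N$, depending only on $d$, such that for all $\eps,\sigma\in(0,1)$ there is $\gamma>0$ with the following property. Let $\tau>0$ be small, and let $h$ be supported in $I_3$, with $\norm h\le\tau$ and $\norm{u_h}_{r,2}\le\gamma\tau$. Then
\[
 h=h_0e_1\cdots e_N,
\]
where $h_0$ is supported in $I_4$, $\norm{h_0}\prec\eps\tau$, and each $e_a$ is $\sigma$-sparse with $\norm{e_a}\prec\tau$.
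\end{lemma}

\begin{proof}
Write $h=F(p)$, $w=\max_{|\beta|=m}|\partial^\beta p|$ and $t=\eps\tau$. Let $O$ be the union of the open cubes on which the mean of $w$ exceeds $t$. Then $w\le t$ outside $O$. By Lemma~\ref{lem:potential}(iv) and the maximal theorem, $|O|\prec(\gamma/\eps)^2$. Also $O\subset I_4$ if $\gamma/\eps$ is small enough.

Let $\cW$ be the family of maximal dyadic cubes $Q$ with $512Q\subset O$. These cubes cover $O$, and a bounded dilate of each of them meets the complement of $O$. If $256Q$ meets $256Q'$, then $\ell(Q)$ and $\ell(Q')$ are comparable. So each cube $256Q$ meets fewer than $N$ of the others, for some $N=N(d)$. Let $\{\chi_Q\}$ be a partition of unity on $O$, with $\chi_Q$ supported in $2Q$ and $\norm{\chi_Q}_j\prec\ell(Q)^{-j}$ for $j\le m$.

Let $P_Q$ be the polynomial of degree less than $m$ with $\int_Q\partial^\beta(p-P_Q)=0$ for $|\beta|<m$. The functions $q_Q=\chi_Q(p-P_Q)$ satisfy
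\begin{equation}
\label{eq:piece}
 \norm{q_Q}_m\prec\sup_{2Q}w .
\end{equation}
The mean of $w$ over any bounded dilate of $Q$ is $\prec t$. By the Poincar\'e inequality and the equivalence of norms on polynomials, it follows that if $2Q$ meets $2Q'$, then
\[
 |\partial^\beta(P_Q-P_{Q'})|\prec t\,\ell(Q)^{m-|\beta|}\quad\text{on }2Q .
\]
On $Q$ we have $\sum_{Q'}\chi_{Q'}P_{Q'}=P_Q+\sum_{Q'}\chi_{Q'}(P_{Q'}-P_Q)$. So the derivatives of order $m$ of this sum are $\prec t$ throughout $O$.

Let $\cQ$ be the set of $Q\in\cW$ with $\sup_{2Q}w>2t$. It is finite, because $w$ is uniformly continuous and $w\le t$ outside $O$. Set $p_0=p-\sum_{\cQ}q_Q$. Outside $O$ we have $p_0=p$ locally, and on $O$ we have
\[
 p_0=\sum_{\cW}\chi_QP_Q+\sum_{\cW\setminus\cQ}q_Q .
\]
By \eqref{eq:piece}, the derivatives of order $m$ of $p_0$ are $\prec t$ everywhere. Since $p_0$ is supported in $I_4$, we conclude that $\norm{p_0}_m\prec\eps\tau$.

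Divide $\cQ$ into classes $\cQ_1,\dots,\cQ_N$, within each of which the cubes $256Q$ are disjoint. For $1\le a\le N$, define
\[
 p_a=p_{a-1}+\sum_{Q\in\cQ_a}q_Q,\qquad e_a=F(p_{a-1})^{-1}F(p_a),
\]
and let $h_0=F(p_0)$. Then $p_N=p$, so $h=h_0e_1\cdots e_N$, and $\norm{e_a}\prec\tau$ by \eqref{eq:piece}.

Put $A=A_{p_{a-1}}$. By Lemma~\ref{lem:potential}(ii), $e_a$ is supported in the union of the sets $A(2Q)$, $Q\in\cQ_a$. Such a set lies in the cube $\hat Q$ of side $4\ell(Q)$ centered at the image of the center of $Q$, and $32\hat Q\subset A(256Q)\subset I_4$. Thus the cubes $32\hat Q$ are disjoint, with total volume $\prec|O|$. This volume is at most $\sigma$ if $\gamma$ is small enough.
\end{proof}

\subsection{Expanding families}

We use the following case of \cite[Corollary C]{BIS}. The result for $SL_2(\R)$ acting on the projective line goes back to \cite{BY}.

\begin{theorem}[Boutonnet, Ioana, Salehi Golsefidy]
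\label{thm:gap}
Let $\mathbf G$ be a connected simple Lie group. Let $\Gamma$ be a dense subgroup whose adjoint action has algebraic matrix entries in some basis of the Lie algebra. Let $\mathbf H$ be a closed subgroup with $\mathbf G/\mathbf H$ compact, and let $\pi$ be the quasi-regular unitary representation on $L^2(\mathbf G/\mathbf H)$. Then every neighbourhood of the identity contains a finite set $\Sigma\subset\Gamma$ such that the operator
\[
 \Pi=\frac1{2|\Sigma|}\sum_{g\in\Sigma}\big(\pi(g)+\pi(g^{-1})\big)
\]
has norm at most $1/2$ on the orthogonal complement of a finite dimensional subspace.
\end{theorem}

\begin{lemma}
\label{lem:expand}
Given $\theta>0$, there are $\sigma_0>0$ and a finite tame family $g_1,\dots,g_K$, with each $\norm{u_{g_i}}_{r+1}$ small, such that
\[
 \int_{I_5}\Big(\frac1K\sum_{i=1}^K\one_E\circ g_i\Big)^2\le\theta\,|E|
\]
for every measurable set $E\subset\R^d$ with $|E|\le\sigma_0$.
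\end{lemma}

\begin{proof}
Take $\mathbf G=PSL_{d+1}(\R)$ in the ordinary case and $\mathbf G=PSp_{2n+2}(\R)$ in the contact case, and let $\Gamma$ be the image of the group of rational matrices. Both groups act transitively on $\R P^d$. The second preserves a contact structure, given in an affine chart by $dz+x\cdot dy-y\cdot dx$. This form is $\eta_0$ in the coordinates $(x,2y,z+x\cdot y)$. In either case we obtain a chart $\R^d$ of full measure, in which $\pi$ acts on $L^2(\R^d)$ by $\pi(g^{-1})\varphi=|\det Dg|^{1/2}\,\varphi\circ g$.

Fix $k$ with $16\cdot4^{-k}\le\theta$. Choose $\Sigma$ as in Theorem~\ref{thm:gap}, in a very small neighbourhood of the identity. List as $g_1,\dots,g_K$, with repetitions, the $K=(2|\Sigma|)^k$ words of length $k$ in the elements of $\Sigma$ and their inverses. Each is the exponential of an element of the Lie algebra close to zero. Cutting off the corresponding vector fields outside a neighbourhood of $I_5$ gives a tame family, with $\norm{u_{g_i}}_{r+1}$ small, and does not change the maps on $I_5$. There we have
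\[
 0\le\frac1K\sum_i\one_E\circ g_i\le2\,\Pi^k\one_E .
\]
Now $\Pi^k$ is the sum of an operator of norm at most $2^{-k}$ and an operator of finite rank. For each $\varphi\in L^2$, the inner product of $\varphi$ with $|E|^{-1/2}\one_E$ is at most $\norm\varphi_{L^2(E)}$ in modulus, and so tends to zero uniformly as $|E|\to0$. Hence $\norm{\Pi^k\one_E}_{L^2}\le2^{1-k}|E|^{1/2}$ when $|E|$ is small enough.
\end{proof}

The next proposition is the heart of the argument. It places no restriction on the number of different sizes among the cubes.

\begin{proposition}
\label{prop:packing}
Given $\eps>0$, there are $\sigma>0$ and a family $g_1,\dots,g_K$ as in Lemma~\ref{lem:expand} with the following property. For every finite family $\cQ$ of disjoint cubes in $I_4$, of total volume at most $\sigma$, there are numbers $a_{Q,i}\ge0$ such that
\[
 \sum_{i=1}^Ka_{Q,i}=1\quad\text{for each }Q,\qquad
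 \sum_{Q\in\cQ}\sum_{i=1}^Ka_{Q,i}\,\one_{g_i(Q)}\le\eps\quad\text{everywhere.}
\]
\end{proposition}

\begin{proof}
Take the family given by Lemma~\ref{lem:expand}, for a value of $\theta$ to be fixed below. Choose $t\ge2^d$ with $13^d/t\le\sigma_0$.

The sets $g_i(Q)$ generate a finite partition of $\R^d$, so we are solving a finite system of linear inequalities. By the minimax theorem, it suffices to show that every finitely supported probability measure $\nu$ satisfies
\begin{equation}
\label{eq:dual}
 \sum_{Q\in\cQ}\min_i\nu(g_i(Q))\le\eps .
\end{equation}

Let $\cR$ be the family of maximal half-open dyadic cubes $R$ with $\nu(R)>t|R|$. These are disjoint and finite in number, and
\[
 \nu(R)\le2^dt|R|,\qquad\sum_{R\in\cR}|R|\le1/t,\qquad\ell(R)\le1/2 .
\]
Define
\[
 E=\bigcup_{R\in\cR}13\bar R,\qquad P=\frac1K\sum_i\one_E\circ g_i,\qquad
 Z=\{\xi\in I_5:P(\xi)\ge1/2\}.
\]
Then $|E|\le13^d/t\le\sigma_0$.

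Fix $Q\in\cQ$. Let $\cR_i(Q)$ be the set of $R\in\cR$ that meet $g_i(Q)$ and have $\ell(R)\ge\ell(Q)$. The set $g_i(Q)$ meets at most $4^d$ dyadic cubes $D$ with $\ell(Q)\le\ell(D)<2\ell(Q)$. Each such $D$ either lies in a member of $\cR_i(Q)$ or satisfies $\nu(D)\le t|D|$. Therefore
\begin{equation}
\label{eq:split}
 \nu(g_i(Q))\le8^dt|Q|+\sum_{R\in\cR_i(Q)}\nu\big(R\cap g_i(Q)\big).
\end{equation}
Let $s_i$ be the largest side of a member of $\cR_i(Q)$, with $s_i=0$ if there is none. Let $J(Q)$ consist of $\lceil K/2\rceil$ indices $i$ for which $s_i$ is smallest. We claim that
\begin{equation}
\label{eq:core}
 R\subset g_i(Z)\qquad\text{whenever $i\in J(Q)$ and $R\in\cR_i(Q)$.}
\end{equation}
Indeed, for at least $K/2$ indices $j$ we have $s_j\ge s_i$. For each of them there is a cube $R_j\in\cR$ that meets $g_j(Q)$ and has $\ell(R_j)\ge\ell(R)\ge\ell(Q)$. A point $\xi\in g_i^{-1}(R)$ lies within $2\ell(R)\le1$ of some point of $Q$. So it lies in $I_5$, and it is within $3\ell(R)$ of every point of $Q$. Then $g_j(\xi)$ is within $6\ell(R_j)$ of $R_j$, and so belongs to $E$. Thus $P(\xi)\ge1/2$, which proves \eqref{eq:core}.

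Now average \eqref{eq:split} over $i\in J(Q)$ and sum over $Q$. For fixed $i$, the sets $g_i(Q)$ are disjoint. By \eqref{eq:core}, the left side of \eqref{eq:dual} is therefore at most
\[
 8^dt\sigma+\frac2K\sum_{i=1}^K\ \sum_{R\in\cR,\ R\subset g_i(Z)}\nu(R)
 \le8^dt\sigma+\frac{2^{d+1}t}K\sum_{i=1}^K|E\cap g_i(Z)| .
\]
The last term is
\[
 \prec t\int_ZP\le2t\int_{I_5}P^2\le2t\theta|E|\prec\theta .
\]
Choose $\theta$ so that this term is at most $\eps/2$. This fixes the family and the number $t$. Then choose $\sigma$ with $8^dt\sigma\le\eps/2$.
\end{proof}

\subsection{Spreading}

\begin{lemma}
\label{lem:spread}
Let $0<\eps<1$, and let $\sigma$ and $g_1,\dots,g_K$ be given by Proposition~\ref{prop:packing}. Every small $\sigma$-sparse diffeomorphism $e$ is a product $e=e^{(K)}\cdots e^{(1)}$ such that, for suitable $c_1,\dots,c_K$, the diffeomorphism
\[
 e'=\big(c_Kg_Ke^{(K)}g_K^{-1}c_K^{-1}\big)\cdots\big(c_1g_1e^{(1)}g_1^{-1}c_1^{-1}\big)
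\]
satisfies $\norm{e'}\prec\eps\norm e$. Here $e'$, the $e^{(i)}$ and the $c_i$ are supported in $I_5$, and $\norm{e^{(i)}}+\norm{c_i}\prec\norm e$.
\end{lemma}

\begin{proof}
Write $e=\prod_Qe_Q$, with $e_Q$ supported in $Q$, and let $a_{Q,i}$ be the weights that Proposition~\ref{prop:packing} assigns to the cubes $32Q$. By Proposition~\ref{prop:fractions},
\[
 e_Q=e_{Q,K}\cdots e_{Q,1},\qquad\norm{e_{Q,i}}\prec a_{Q,i}\norm e,
\]
with $e_{Q,i}$ supported in $Q$. Set $e^{(i)}=\prod_Qe_{Q,i}$. Since the cubes are disjoint, $e=e^{(K)}\cdots e^{(1)}$.

The conjugate $g_ie_{Q,i}g_i^{-1}$ has norm $\prec a_{Q,i}\norm e$. It is supported in the cube $Q_i$ of side $2\ell(Q)$ centered at the image under $g_i$ of the center of $Q$. We have $8Q_i\subset g_i(32Q)\subset I_5$, so for fixed $i$ the cubes $8Q_i$ are disjoint.

Starting from $h_0=\id$, apply Lemma~\ref{lem:super} successively to obtain $h_i=c_ig_ie^{(i)}g_i^{-1}c_i^{-1}h_{i-1}$ with
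\[
 |u_{h_i}-u_{h_{i-1}}|_r\prec\norm e\sum_Qa_{Q,i}\,\one_{g_i(32Q)} .
\]
Summing these pointwise estimates and using Proposition~\ref{prop:packing} gives $\norm{h_i}\prec\eps\norm e$ for every $i$. In particular, the $h_i$ remain small, so the induction can continue. Take $e'=h_K$.
\end{proof}

\begin{proposition}
\label{prop:reduction}
There are integers $L,N,K$, a tame family $\mathcal T$, and positive constants $\tau_0,C,C_0,C_1,\dots$ with the following property. For every $f$ supported in $I_1$ with $\norm f\le\tau_0$, there is $f^+$ supported in $I_1$, with $\norm{f^+}\le\frac12\norm f$, which is related to $f$ by identities
\begin{gather*}
 f=f_L'S_L\cdots f_1'S_1,\qquad
 (T_Lf_L'T_L^{-1})\cdots(T_1f_1'T_1^{-1})=h_0e_1\cdots e_N,\\
 e_a=e_a^{(K)}\cdots e_a^{(1)},\qquad
 e_a'=\prod_{i=K}^{1}c_{a,i}\,g_i\,e_a^{(i)}g_i^{-1}c_{a,i}^{-1}\qquad(1\le a\le N),\\
 f^+=D\,h_0e_1'\cdots e_N'\,D^{-1}.
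\end{gather*}
Here $T_i$, $g_i$ and $D$ belong to $\mathcal T$. All the other diffeomorphisms are supported in $I_6$ and have norm at most $C\norm f$. Moreover, $S_i=F(q_i)$ with $\norm{q_i}_j\le C_j\norm f$ for all $j$.
\end{proposition}

\begin{proof}
Let $D$ be a fixed map with $D(I_5)\subset I_1$, obtained by cutting off the flow of dilations. Given $\eps$, take $\sigma$ and the $g_i$ from Proposition~\ref{prop:packing}. Then take $\gamma$ from Lemma~\ref{lem:truncate}, and finally $L$ and $\delta$ from Lemma~\ref{lem:average}.

Apply Lemma~\ref{lem:average} to $f$. Apply Lemma~\ref{lem:truncate} to the resulting $h$, with $\tau$ a fixed multiple of $\norm f$, and apply Lemma~\ref{lem:spread} to each $e_a$. We obtain the stated identities, with $\norm{f^+}\prec\eps\norm f$. The implied constant depends only on $d$ and $r$, so we may choose $\eps$ to make $\norm{f^+}\le\frac12\norm f$.
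\end{proof}

\section{The algebraic structure of the groups}
\label{sec:simple}

We now iterate Proposition~\ref{prop:reduction}. The successive steps are performed in disjoint regions of $\R^d$, so that infinitely many of them cost only finitely many commutators. We use the following theorem of Thurston \cite{Th} (see also \cite{Ep2,Ba}) in the ordinary case, and of Rybicki \cite{Ry} in the contact case.

\begin{theorem}[Thurston, Rybicki]
\label{thm:smooth}
The identity component of the group of compactly supported $C^\infty$ diffeomorphisms of $\R^d$ is perfect. So is that of the group of compactly supported $C^\infty$ contact diffeomorphisms of $(\R^{2n+1},\eta_0)$.
\end{theorem}

\subsection{Sequences of diffeomorphisms}

Let $z$ denote the last coordinate on $\R^d$. Let $\phi_0$ be a dilation followed by a translation in $z$, chosen to map $I_6$ into $I_1\cap\{1/2<z<1\}$. Let $\psi$ be the time-one map of $-z^2\partial_z$ in the ordinary case, and of the field with Hamiltonian $-z^2$ in the contact case. By cutting off, we regard $\phi_0$ and $\psi$ as smooth elements of $G$, without changing them on $I_6$ and on $I_1\cap\{z\ge0\}$, respectively.

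On the latter set, $\psi^k$ replaces $z$ by $z/(1+kz)$. In the contact case it also replaces $y$ by $y/(1+kz)^2$. The other coordinates are unchanged. Put $\phi_k=\psi^k\phi_0$. The sets $\phi_k(I_6)$ are disjoint, since $k+1<1/z<k+2$ on the $k$-th one. The explicit formulas show that each derivative of $u_{\phi_k}$ on $I_6$, and each derivative of $\phi_k^{-1}$ on $\phi_k(I_6)$, is bounded by a polynomial in $k$. By \eqref{eq:conj}, for every $j\ge2$ there is therefore a polynomial $R_j$ such that
\begin{equation}
\label{eq:poly}
 \norm{u_{\phi_kf\phi_k^{-1}}}_j\le R_j(k)\,\norm{u_f}_j
\end{equation}
whenever $f$ is supported in $I_6$ and $\norm{u_f}_j\le1$.

Let $\cG$ be the set of sequences $\mathbf f=(f_k)_{k\ge0}$ of elements of $G$, supported in $I_6$, such that $\norm{f_k}$ tends to zero faster than every power of $1/k$. By Lemma~\ref{lem:comp}, it is a group under termwise composition. By \eqref{eq:poly}, the product
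\[
 \Phi(\mathbf f)=\prod_{k\ge0}\phi_kf_k\phi_k^{-1}
\]
converges, with its displacement, in $C^r$. It is a finite product of elements of $G$ times a small diffeomorphism, and so it lies in $G$. The supports of the factors are disjoint, so $\Phi:\cG\to G$ is a homomorphism. We write $[\mathbf f]$ for the class of $\Phi(\mathbf f)$ in the abelian group $G/[G,G]$.

\begin{lemma}
\label{lem:sequences}
\textup{(i)} Let $\mathbf f\in\cG$ satisfy $\norm{f_k}=O(2^{-k})$, and let the $g_k$ belong to a tame family. Then $[(g_kf_kg_k^{-1})]=[\mathbf f]$.

\textup{(ii)} Let $S_k=F(q_k)$, where $\norm{q_k}_j=O(2^{-k})$ for every $j$. Then $[(S_k)]=0$.
\end{lemma}

\begin{proof}
(i) The sequence $(g_k)$ need not lie in $\cG$, so we take roots. Let $g_k$ be the time-one map of the field $Y_k$. Set $n_k=\lceil2^{k/2}\rceil$, and let $b_k$ be the time-$1/n_k$ map of $Y_k$. Then $\norm{b_k}=O(2^{-k/2})$. The powers $b_k^j$, $0\le j\le n_k$, form a tame family. By Lemma~\ref{lem:comp}(ii), the product
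\[
 w_k=(b_kf_kb_k^{-1})(b_k^2f_kb_k^{-2})\cdots(b_k^{n_k-1}f_kb_k^{1-n_k})
\]
has norm $O(n_k2^{-k})=O(2^{-k/2})$. So $(b_k)$ and $(w_k)$ lie in $\cG$. The assertion now follows from the identity
\[
 b_k\,(f_kw_k)\,b_k^{-1}=w_k\,(g_kf_kg_k^{-1}).
\]

(ii) By Lemma~\ref{lem:potential}(ii), $\norm{u_{S_k}}_j=O(2^{-k})$ for every $j$. By \eqref{eq:poly}, the product defining $\Phi((S_k))$ converges in $C^\infty$. Each factor is smoothly isotopic to the identity with compact support. So is a sufficiently far tail of the product, since it is small and has a smooth potential. Theorem~\ref{thm:smooth} applies.
\end{proof}

\subsection{Perfectness}

\begin{theorem}
\label{thm:perfect}
For every $r\ge2$, the groups $\cD^r(\R^d)$ and $\cD^r_{cont}(\R^{2n+1})$ are perfect.
\end{theorem}

\begin{proof}
Any element of $G$, together with a path joining it to the identity, can be conjugated into $I_1$ by a cut-off dilation. After subdividing the path, we need only show that $f\in[G,G]$ when $f$ is supported in $I_1$ and $\norm f\le\tau_0$.

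Define $f_0=f$ and $f_{k+1}=f_k^+$ by Proposition~\ref{prop:reduction}. Then $\norm{f_k}\le2^{-k}\tau_0$, so $\mathbf f=(f_k)$ and $\mathbf f^+=(f_{k+1})$ lie in $\cG$. As $k$ varies, each letter in the identities of Proposition~\ref{prop:reduction} defines a sequence. The number of letters does not depend on $k$. Each sequence either lies in a tame family or has norms $O(2^{-k})$. We denote the sequences by bold letters.

Conjugation by $\mathbf c_{a,i}\in\cG$ does not change classes. By Lemma~\ref{lem:sequences}, neither does conjugation by the tame sequences, and $[\mathbf S_i]=0$. Consequently,
\[
 [\mathbf f]=\sum_{i=1}^L[\mathbf f_i']
 =[\mathbf h_0]+\sum_{a=1}^N[\mathbf e_a]
 =[\mathbf h_0]+\sum_{a=1}^N[\mathbf e_a']
 =[\mathbf f^+].
\]
On the other hand, $\psi\phi_k=\phi_{k+1}$ gives
\[
 \Phi(\mathbf f)=(\phi_0f\phi_0^{-1})\,\big(\psi\,\Phi(\mathbf f^+)\,\psi^{-1}\big).
\]
So the class of $f$ in $G/[G,G]$ is $[\mathbf f]-[\mathbf f^+]=0$.
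\end{proof}

\subsection{Simplicity}

It remains to pass from $\R^d$ to $M$, which we do by the standard argument of \cite{Ep1}. Write $G(M)$ for $\cD^r(M)$ or $\cD^r_{cont}(M)$. For a coordinate neighbourhood $U\subset M$, regard $G(U)$ as a subgroup of $G(M)$. In the contact case, we use Darboux coordinates.

\begin{lemma}
\label{lem:fragment}
If $\mathcal U$ is a cover of $M$ by coordinate neighbourhoods, then the subgroups $G(U)$, $U\in\mathcal U$, generate $G(M)$.
\end{lemma}

\begin{proof}
It suffices to factor an element $f$ that is supported in a fixed compact set and is sufficiently close to the identity. Cover the compact set by finitely many open sets $V_i$, each with closure in the interior of a coordinate cube contained in some $U_i\in\mathcal U$.

The formulas in the proof of Lemma~\ref{lem:potential} are local, and they define a potential $p$ for $f$ near the first cube. Let $\chi$ be supported in the interior of this cube and equal to $1$ near $\overline{V_1}$. Then $f_1=F(\chi p)$ lies in $G(U_1)$, is close to the identity, and agrees with $f$ on $V_1$. It is also the identity on every open set on which $f$ is, because $p$ vanishes there. Replace $f$ by $f_1^{-1}f$ and repeat with $V_2,V_3,\dots$. After the last step we are left with the identity.
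\end{proof}

\begin{theorem}
\label{thm:ordinary}
Let $M$ be a connected smooth manifold without boundary, of dimension $d\ge1$. Then $\cD^r(M)$ is simple for every integer $r\ge2$. In particular, $\cD^{d+1}(M)$ is simple.
\end{theorem}

\begin{theorem}
\label{thm:contact}
Let $(M,\eta)$ be a connected contact manifold without boundary, of dimension at least three. Then $\cD^r_{cont}(M)$ is simple for every integer $r\ge2$.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:ordinary} and \ref{thm:contact}]
Let $\mathcal N$ be a normal subgroup of $G(M)$ containing an element $g\ne\id$. Choose an open coordinate cube $W$, centered at the origin of its chart, with $g(W)\cap W=\emptyset$.

The group $G(W)$ is perfect. Indeed, by Theorem~\ref{thm:perfect}, an element $f\in G(W)$ is a product of commutators in $G$. Hence $D_tfD_t^{-1}$ is a product of commutators in $G(W)$ for sufficiently small $t$. This element is conjugate to $f$ in $G(W)$, by a cut-off dilation.

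For $a,b\in G(W)$, the element $ga^{-1}g^{-1}$ commutes with $a$ and $b$. Thus $[a,b]=[[a,g],b]\in\mathcal N$, and so $G(W)\subset\mathcal N$.

The smooth elements of $G(M)$ act transitively on $M$. Therefore every point has a coordinate neighbourhood $U$ such that $G(U)$ is conjugate to a subgroup of $G(W)$. By Lemma~\ref{lem:fragment}, $\mathcal N=G(M)$.
\end{proof}

\begin{remark}
Together with Mather's theorem for $r=1$ and Thurston's for $r=\infty$, Theorem~\ref{thm:ordinary} shows that $\cD^r(M)$ is simple for all $1\le r\le\infty$, in every dimension.
\end{remark}

\begin{remark}
The regularity of the conformal factor enters Theorem~\ref{thm:contact} through Lemma~\ref{lem:potential}. It makes the potentials fill out a neighbourhood of zero in $C^{r+1}$, where Whitney cubes can be used. We do not treat the larger group considered in \cite{Ts}, in which $\lambda_f$ is only of class $C^{r-1}$, nor the Folland-Stein groups of \cite{BD}.
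\end{remark}

\end{document}
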